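\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OK}{\mathcal{O}_{\K}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bfS}{{\bf S}}

\begin{document}

\title{Gaps between solutions of polynomial-factorial equations,
and applications to Brocard's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
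\maketitle

\begin{abstract}
Let $P$ be a rational polynomial of degree at least $2$. We study the integers $n$ such that $n!$ is a value of $P$ at an integer. We prove that those up to $N$ lie in $O(\sqrt{\log N})$ intervals of the form $[T,T(\log N)^2]$. In particular, almost all dyadic intervals contain no solution $n$ of the Brocard--Ramanujan equation $n!+1=x^2$. We deduce that there are $O((\log N)^{5/2}\log\log N)$ such integers up to $N$, and we show that there are only $O(\log\log N)$ when $P$ has an irrational root. The bound of Bui, Pratt and Zaharescu was $O(N^{33/34})$. The proof uses Roth's method, with a number of variables and a set of primes that both grow with $N$. The conjectured finiteness of the set of solutions remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

Given a polynomial $P\in\Q[X]$ of degree at least $2$, let $\bfS_P$ be the set of integers $n\geq 1$ for which the equation
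\begin{equation}\label{eq:main}
P(x)=n!
\end{equation}
has a solution $x\in\Z$. This set is conjectured to be finite. The best known case is $P=X^2-1$: Brocard \cite{brocard} in 1876, and Ramanujan \cite{ramanujan} in 1913, asked whether $n!+1$ is a square for some $n$ other than $4$, $5$ and $7$.

Finiteness follows from the $abc$ conjecture, by work of Overholt \cite{overholt} for $X^2-1$ and of Luca \cite{luca} in general. Unconditionally it is known only for special polynomials. These include $X^k\pm1$ with $k\geq 3$ (Erd\H os and Obl\'ath \cite{EO}, Pollack and Shapiro \cite{PS}), irreducible polynomials, and several families treated by Berend and Harmse \cite{BH}. For an arbitrary $P$, Berend and Osgood \cite{BO} answered a question of Erd\H os by proving that $\bfS_P$ has density zero. The strongest bound we know of in the literature, even for $X^2-1$, is the following one \cite{BPZ}.

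\begin{thmx}[Bui, Pratt, Zaharescu]\label{theoBPZ}
For any $P\in\Q[X]$ of degree at least $2$, the set $\bfS_P$ has $O(N^{33/34})$ elements up to $N$.
\end{thmx}

Both \cite{BO} and \cite{BPZ} compare solutions that are close to each other. Arguments of this kind say nothing about a set with one element between $2^j$ and $2^{j+1}$ for each $j$. Our main result compares solutions of very different sizes, and it shows that $\bfS_P$ is much thinner than such a set. Throughout the introduction $N$ is large, and the constants depend only on $P$.

\begin{theo}\label{theo1}
Let $P\in\Q[X]$ have degree at least $2$. Then $\bfS_P\cap[1,N]$ is contained in a union of $O(\sqrt{\log N})$ intervals of the form $[T,T(\log N)^2]$.
\end{theo}

\begin{coro}\label{coro1}
Let $P\in\Q[X]$ have degree at least $2$, for instance $P=X^2-1$.

$(i)$ Among the intervals $[2^j,2^{j+1})$ with $0\leq j\leq J$, only $O(\sqrt J\log J)$ meet $\bfS_P$.

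$(ii)$ There exists $c>0$ such that $[\sqrt N,N]$ contains an interval $[T,Te^{c\sqrt{\log N}}]$ disjoint from $\bfS_P$.
\end{coro}

Combining Theorem \ref{theo1} with an elementary estimate in short intervals, we replace the power of $N$ in Theorem \ref{theoBPZ} with a power of $\log N$.

\begin{theo}\label{theo2}
Let $P\in\Q[X]$ have degree at least $2$. Then $\bfS_P$ has $O((\log N)^{5/2}\log\log N)$ elements up to $N$.
\end{theo}

The method gives much more unless all roots of $P$ are rational.

\begin{theo}\label{theo3}
Let $P\in\Q[X]$ have at least one irrational root. Then $\bfS_P\cap[\sqrt N,N]$ has $O(1)$ elements. Consequently $\bfS_P$ has $O(\log\log N)$ elements up to $N$.
\end{theo}

These results fall short of the conjecture. We do not prove that $\bfS_P$ is finite, and we obtain no bound on the size of an individual solution.

\medskip

Let us explain the idea behind Theorem \ref{theo1}. If Eq.~\eqref{eq:main} holds, then $x$ is $p$-adically close to a root of $P$ for each prime $p\leq n$. The $p$-adic version of Roth's theorem \cite{roth,ridout} does not apply, because the set of primes grows with $n$ and the root depends on both $p$ and $x$. Given $m$ solutions $(n_i,x_i)$, each prime therefore selects an $m$-tuple of roots, and there are exponentially many possible tuples. Wirsing \cite{wirsing} met a similar difficulty when approximating by algebraic numbers of bounded degree.

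We start from the products $\prod_i P(X_i)^{a_i}$. At $(x_1,\ldots,x_m)$ they are exactly as large as they are divisible, whatever tuples are selected, so they yield neither a gain nor a loss. By a large deviation estimate, a combination of similar products can be made to vanish to a substantially higher order at $e^{cm}$ tuples of our choice, where $c>0$. We choose the tuples selected by the primes $p\leq e^{cm}$. In suitable units this gains about $m^2$, whereas all losses add up to $O(\log N)$. Hence $m\ll\sqrt{\log N}$. Since $m$ tends to infinity with $N$, it is essential to use Evertse's form \cite{evertse} of Roth's lemma, in which the ratios of the degrees need only be polynomial in $m$.

\bigskip

The paper is organized as follows. In \S\ref{sec2} we fix the notation and state two inequalities, one for distant solutions and one for neighbouring solutions. We deduce the results above from them in \S\ref{sec3}. The first inequality is proved in \S\ref{sec4}, and the second in \S\ref{sec5}.

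\section{Two inequalities for families of solutions}\label{sec2}

\subsection{Reductions and notation}\label{ssec:notation}

Let $k\geq2$ be the degree of $P$. Choose an integer $s\geq 1$ such that $sP\in\Z[X]$, and let $a$ be the leading coefficient of $sP$. Then $a^{k-1}sP(X)=\widetilde P(aX)$ for a monic polynomial $\widetilde P\in\Z[X]$, which has an irrational root if and only if $P$ does. It is therefore enough to prove our results for the equation
\begin{equation}\label{eq:monic}
P(x)=A\,n!,\qquad P\in\Z[X]\mbox{ monic of degree }k\geq2,\quad A\in\Z\setminus\{0\}.
\end{equation}
If $P$ is a power of a linear polynomial, this equation has only finitely many solutions: for large $n$, a prime in $(n/2,n]$ divides $A\,n!$ exactly once. So we assume from now on that $P$ has at least two distinct roots.

A \emph{solution} is a pair $(n,x)\in\Z^2$ with $n\geq1$ that satisfies Eq.~\eqref{eq:monic}, and $\bfS$ is the set of all $n$ that occur. The constants implied by $O$ and $\ll$ depend only on $P$ and $A$. Any solution satisfies
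\begin{equation}\label{eq:sizex}
n!\ll(|x|+1)^k\ll n!.
\end{equation}

Let $\calR$ be the set of distinct roots of $P$, let $\K=\Q(\calR)$, and let $\OK$ be the ring of integers of $\K$. For each prime $p$ we fix a valuation $v_p$ on $\K$ with $v_p(p)=1$. We put
$$
\Delta=\prod_{\rho,\rho'\in\calR,\ \rho\neq\rho'}|\rho-\rho'|.
$$
This is a positive integer, and $v_p(\rho-\rho')\leq v_p(\Delta)$ for any distinct $\rho,\rho'\in\calR$.

\begin{defi}
A root $\rho\in\calR$ is \emph{remote from $x\in\Z$ at $p$} if $v_p(x-\rho)\leq v_p(\Delta)$.
\end{defi}

We denote by $\calQ$ the set of primes that do not split completely in $\K$.

\begin{lem}\label{lemremote}
$(i)$ Let $x\in\Z$, and let $\rho\in\calR$ be such that $v_p(x-\rho)$ is maximal. Then every other root is remote from $x$ at $p$.

$(ii)$ If $p\in\calQ$, then some root is remote at $p$ from all integers.
\end{lem}

\begin{proof}
For $\rho'\neq\rho$ we have $v_p(x-\rho')\leq v_p(\rho-\rho')$ by the ultrametric inequality, and $(i)$ follows. If $p\in\calQ$, the decomposition group of $v_p$ contains an element $\sigma\neq1$, and $\sigma\rho\neq\rho$ for some root $\rho$. For any $x\in\Z$ we have $v_p(x-\rho)=v_p(x-\sigma\rho)$. Hence $v_p(x-\rho)\leq v_p(\rho-\sigma\rho)\leq v_p(\Delta)$.
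\end{proof}

We shall use the classical estimates
\begin{equation}\label{eq:mertens}
\sum_{p\leq y}\frac{\log p}{p}=\log y+O(1),\qquad \sum_{p\leq y}\log p\ll y,\qquad v_p(n!)\geq\frac np-1.
\end{equation}
The first one also holds for the prime ideals of $\K$, with $p$ replaced by the norm \cite{landau}. A prime that splits completely has $[\K:\Q]$ prime ideals of norm $p$ above it. So if $P$ has an irrational root, then
\begin{equation}\label{eq:mertensK}
\sum_{p\in\calQ,\ p\leq y}\frac{\log p}{p}\geq\frac12\log y-O(1).
\end{equation}

\subsection{Statement of the inequalities}

We let $g=100k^2$. The following result is the main step of the paper.

\begin{prop}\label{prop1}
There exist $m_0$ and $C_0$, depending only on $P$ and $A$, with the following property. Let $m\geq m_0$, and let $(n_1,x_1),\ldots,(n_m,x_m)$ be solutions such that
\begin{equation}\label{eq:sep}
n_1\geq m^{4m}\qquad\mbox{and}\qquad n_{i+1}\geq 2m^3n_i\quad(1\leq i<m).
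\end{equation}
Let $\calP$ be a set of primes not exceeding $n_1$, and let $\calC\subset\calR^m$ have at most $e^{m/g}$ elements. Assume that for each $p\in\calP$ there exists $(\rho_1,\ldots,\rho_m)\in\calC$ such that $\rho_i$ is remote from $x_i$ at $p$ for all $i$. Then
$$
m\sum_{p\in\calP}\frac{\log p}{p}\leq C_0\log n_m.
$$
\end{prop}

The second inequality is elementary. It is not needed for Theorem \ref{theo1}.

\begin{prop}\label{prop2}
There exists $C_1$, depending only on $P$ and $A$, with the following property. Let $1\leq h\leq T$ be integers, and let $(n_1,x_1),\ldots,(n_M,x_M)$ be solutions with pairwise distinct $n_i\in[T,T+h]$. Let $\calP$ be a set of primes. Assume that for each $p\in\calP$, some root is remote at $p$ from all of $x_1,\ldots,x_M$. Then
$$
M\Big(\sum_{p\in\calP}v_p(T!)\log p-kh\log(2T)-C_1\Big)\leq k^2\log T!.
$$
\end{prop}

\section{Proofs of the main results}\label{sec3}

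In this section we assume Propositions \ref{prop1} and \ref{prop2}.

\subsection{Proof of Theorem \ref{theo1} and Corollary \ref{coro1}}

Let $m=\lceil C\sqrt{\log N}\rceil$, where $C$ is a large constant. For large $N$ we have $m\geq m_0$ and $2m^3\leq(\log N)^2$. Since $\log(m^{4m})\ll m\log\log N$, the interval $[1,m^{4m}]$ is covered by $O(m)$ intervals of the form $[T,T(\log N)^2]$.

Let $n_1$ be the least element of $\bfS\cap[m^{4m},N]$, and let $n_{i+1}$ be the least element of this set larger than $n_i(\log N)^2$, as long as such elements exist. The intervals $[n_i,n_i(\log N)^2]$ cover $\bfS\cap[m^{4m},N]$. It is enough to prove that there are fewer than $m$ of them.

Otherwise we obtain solutions $(n_1,x_1),\ldots,(n_m,x_m)$ that satisfy \eqref{eq:sep}. Let $\calP$ be the set of all primes $p\leq e^{m/g}$. Since $P$ has at least two distinct roots, Lemma \ref{lemremote}$(i)$ provides for each $p\in\calP$ a tuple $(\rho_1,\ldots,\rho_m)$ with $\rho_i$ remote from $x_i$ at $p$. Let $\calC$ be the set of these tuples, one for each $p$. Proposition \ref{prop1} and \eqref{eq:mertens} yield
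$$
m\Big(\frac mg-O(1)\Big)\leq C_0\log N.
$$
This is false for large $N$ if $C^2>gC_0$, and Theorem \ref{theo1} is proved.

An interval $[T,T(\log N)^2]$ meets $O(\log\log N)$ dyadic intervals, so part $(i)$ of Corollary~\ref{coro1} follows with $N=2^{J+1}$. On the logarithmic scale, $[\sqrt N,N]$ has length $\frac12\log N$, and the intervals of Theorem \ref{theo1} have total length $o(\log N)$. Their complement in $[\sqrt N,N]$ has $O(\sqrt{\log N})$ components. One of these has length $\gg\sqrt{\log N}$, which proves $(ii)$.

\subsection{Proof of Theorem \ref{theo2}}

Let $T$ be a large integer and $h=\lfloor T/(10k\log T)\rfloor$. For each $n\in\bfS\cap[T,T+h]$ choose a solution $(n,x)$. Fix two distinct roots of $P$. By Lemma \ref{lemremote}$(i)$, one of them is remote at $2$ from at least half of these integers $x$. We apply Proposition \ref{prop2} to the corresponding solutions, with $\calP=\{2\}$. We have
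$$
v_2(T!)\log2\geq T/3\qquad\mbox{and}\qquad kh\log(2T)\leq T/5.
$$
Hence $\bfS\cap[T,T+h]$ has $O(\log T)$ elements.

An interval $[T,2T]$ is covered by $O(\log T)$ such short intervals. So each dyadic interval that meets $[1,N]$ contains $O((\log N)^2)$ elements of $\bfS$. By Corollary \ref{coro1}$(i)$, only $O(\sqrt{\log N}\log\log N)$ of them contain any. This proves Theorem \ref{theo2}.

\subsection{Proof of Theorem \ref{theo3}}

Assume that $P$ has an irrational root. Fix an integer $m\geq m_0$ such that $m>4C_0$ and $e^{m/g}\geq k$, and let $N$ be large.

Suppose that $(n_1,x_1),\ldots,(n_m,x_m)$ are solutions with $n_i\in[\sqrt N,N]$ and $n_{i+1}\geq2m^3n_i$. By Lemma \ref{lemremote}$(ii)$, Proposition \ref{prop1} applies with
$$
\calP=\calQ\cap[1,n_1]\qquad\mbox{and}\qquad\calC=\{(\rho,\ldots,\rho):\rho\in\calR\}.
$$
Using \eqref{eq:mertensK} we get $m(\frac14\log N-O(1))\leq C_0\log N$, which is false. Therefore $\bfS\cap[\sqrt N,N]$ is covered by fewer than $m$ intervals of the form $[T,2m^3T]$.

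Now let $T$ be a large integer, and apply Proposition \ref{prop2} with $\calP=\calQ$ and $h=\lfloor T/(4k)\rfloor$. By \eqref{eq:mertens} and \eqref{eq:mertensK},
$$
\sum_{p\in\calQ}v_p(T!)\log p-kh\log(2T)\geq\frac14T\log T-O(T).
$$
So $\bfS\cap[T,T+h]$ has $O(1)$ elements. Since $m$ is fixed, the same holds for $\bfS\cap[\sqrt N,N]$. Replacing $N$ with $N^{1/2}$, $N^{1/4}$, and so on, we reach a bounded range in $O(\log\log N)$ steps. This concludes the proof of Theorem \ref{theo3}.

\section{Proof of Proposition \ref{prop1}: Roth's method}\label{sec4}

We construct an auxiliary polynomial in \S\ref{ssec:aux}, and obtain a non-zero integer from it in \S\ref{ssec:nonzero}. We then compare the size of this integer (\S\ref{ssec:upper}) with its divisibility by primes (\S\ref{ssec:lower}). No implied constant in this section depends on $m$.

\subsection{Preliminary results}\label{ssec:tools}

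For a polynomial $F$ with complex coefficients, let $\|F\|$ be the sum of the moduli of its coefficients. We use the divided derivatives $\partial_j=\frac1{j!}(\frac{d}{dX})^j$, and $\partial_{\bf j}=\prod_i\frac1{j_i!}(\frac{\partial}{\partial X_i})^{j_i}$ in several variables. The following statement is a special case of \cite[Theorem 3]{evertse}.

\begin{thmx}[Evertse]\label{theoroth}
Let $m\geq2$, and let $D_1,\ldots,D_m$ be positive integers such that $D_i/D_{i+1}\geq2m^3$ for $1\leq i<m$. Let $F\in\Z[X_1,\ldots,X_m]$ be non-zero, of degree at most $D_i$ in $X_i$. Let $x_1,\ldots,x_m$ be non-zero integers such that
$$
D_i\log|x_i|>(3m^3)^m\big(D_1+\cdots+D_m+\log\|F\|\big)\qquad(1\leq i\leq m).
$$
Then $\partial_{\bf j}F(x_1,\ldots,x_m)\neq0$ for some ${\bf j}=(j_1,\ldots,j_m)$ with $\sum_ij_i/D_i<1$.
\end{thmx}

We also need two standard facts.
\begin{itemize}
\item Siegel's lemma \cite[\S2.9]{BG}. Consider a homogeneous linear system in $U$ unknowns, with at most $U/2$ equations, and with integer coefficients bounded by $B\geq1$. It has a non-zero integer solution bounded by $UB$.
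\item Hoeffding's inequality \cite{hoeffding}. Let $Y_1,\ldots,Y_m$ be independent random variables, each with values in an interval of length $\ell$. The probability that their sum is at least $t>0$ below its mean is at most $\exp(-2t^2/(m\ell^2))$.
\end{itemize}

Given a monic polynomial $Q\in\OK[X]$ of degree $q\geq1$ and an integer $\nu\geq0$, we write $\nu=qb+r$ with $0\leq r<q$, and we put
$$
Q^{[\nu]}=Q^bX^r.
$$
This polynomial is monic of degree $\nu$. So the $Q^{[\nu]}$ with $\nu\leq D$ form a basis of the $\OK$-module of polynomials of degree at most $D$.

\begin{lem}\label{lemQ}
$(i)$ If $G=\sum_\nu c_\nu Q^{[\nu]}$ has degree at most $D$, then $\sum_\nu|c_\nu|\leq\|Q\|^D\|G\|$.

$(ii)$ The polynomial $\partial_jQ^{[\nu]}$ is divisible in $\OK[X]$ by $Q^{\max(b-j,0)}$, where $b=\lfloor\nu/q\rfloor$.
\end{lem}

\begin{proof}
If $r<q-1$ we have $XQ^{[\nu]}=Q^{[\nu+1]}$. If $r=q-1$ we have $XQ^{[\nu]}=Q^{[\nu+1]}+(X^q-Q)Q^b$. So multiplication by $X$ multiplies the sum of the moduli of the coordinates by at most $\|Q\|$, and $(i)$ follows. For $(ii)$, note that $\partial_jQ^{[\nu]}$ is the coefficient of $Y^j$ in $Q(X+Y)^b(X+Y)^r$, and that $Q(X+Y)\equiv Q(X)$ modulo $Y$.
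\end{proof}

\subsection{Construction of the auxiliary polynomial}\label{ssec:aux}

We now work under the assumptions of Proposition \ref{prop1}. Let $L\geq mn_m^2$ be a common multiple of $n_1,\ldots,n_m$, and let $d_i=L/n_i$. Then
\begin{equation}\label{eq:di}
\sum_{i=1}^md_i\leq2d_1\leq 2L,\qquad\sum_{i=1}^m\frac1{d_i}\leq1,\qquad\sum_{i=1}^mn_i\log n_i\leq L.
\end{equation}
Let $\calN$ be the set of all $\nu=(\nu_1,\ldots,\nu_m)\in\Z^m$ such that $0\leq\nu_i<k(d_i+1)$. We have $\#\calN\leq e^{O(d_1)}$, and $\nu_i\leq2kd_i$ for $\nu\in\calN$. For such a $\nu$ we write $a_i=\lfloor\nu_i/k\rfloor$, so that $0\leq a_i\leq d_i$.

Let $\calA$ be the set of those $\nu\in\calN$ for which
\begin{equation}\label{eq:strip}
\Big|\sum_{i=s}^m\Big(\frac{a_i}{d_i}-\frac12\Big)\Big|\leq g\qquad\mbox{for all }s\in\{1,\ldots,m\}.
\end{equation}
These conditions will take care of the primes that divide only some of the $n_i!$.

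\begin{lem}\label{lemstrip}
We have $\#\calA\geq\frac12e^{-m/g}\,\#\calN$.
\end{lem}

\begin{proof}
Choose $\nu$ uniformly at random in $\calN$. The variables $a_i/d_i-1/2$ are independent and symmetric, with values in $[-\frac12,\frac12]$. Starting from $i=m$, split the indices into $\lceil m/g\rceil$ consecutive groups of size at most $g$. For each group, require that the product of the sum over this group with the sum over all previous groups be non-positive. By symmetry, each requirement has conditional probability at least $1/2$. If all of them hold, the partial sums have modulus at most $g/2$ at the end of each group, hence at most $g$ everywhere. Therefore $\#\calA\geq2^{-\lceil m/g\rceil}\#\calN$.
\end{proof}

For $\rho\in\calR$ we let $Q_\rho=P/(X-\rho)$. This is a monic polynomial in $\OK[X]$, of degree $k-1\geq1$.

\begin{lem}\label{lemaux}
If $m_0$ is large enough, there exist integers $f_\nu$ $(\nu\in\calA)$, not all zero, with $\sum_\nu|f_\nu|\leq e^{O(d_1)}$, such that the polynomial
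\begin{equation}\label{eq:F}
F=\sum_{\nu\in\calA}f_\nu\prod_{i=1}^mP^{[\nu_i]}(X_i)
\end{equation}
has the following property. For each $(\rho_1,\ldots,\rho_m)\in\calC$, in the expansion
\begin{equation}\label{eq:FQ}
F=\sum_{\mu\in\calN}c_\mu\prod_{i=1}^mQ_{\rho_i}^{[\mu_i]}(X_i),\qquad c_\mu\in\OK,
\end{equation}
we have $c_\mu=0$ unless
\begin{equation}\label{eq:mu}
\sum_{i=1}^m\frac{\mu_i}{d_i}\geq m\Big(\frac k2-\frac14\Big).
\end{equation}
\end{lem}

\begin{proof}
Choose $\mu$ uniformly at random in $\calN$. The variables $\mu_i/d_i$ are independent, take values in $[0,2k]$, and have mean at least $k/2$. By Hoeffding's inequality with $t=m/4$, condition \eqref{eq:mu} fails for at most $e^{-m/(32k^2)}\#\calN$ tuples $\mu$.

Each $c_\mu$ is a linear form in the unknowns $f_\nu$, with coefficients in $\OK$. The set of polynomials $Q_\rho$ is stable under Galois conjugation. So Lemma \ref{lemQ}$(i)$, applied in each variable, shows that all conjugates of these coefficients are bounded by $e^{O(d_1)}$. Using an integral basis of $\K$, we obtain a system with coefficients in $\Z$ bounded by $e^{O(d_1)}$. The number of its equations is at most
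$$
[\K:\Q]\,e^{m/g}\,e^{-m/(32k^2)}\,\#\calN.
$$
Since $2/g<1/(32k^2)$, Lemma \ref{lemstrip} shows that this is at most $\frac12\#\calA$ when $m$ is large enough. Siegel's lemma concludes the proof.
\end{proof}

\subsection{A non-zero integer}\label{ssec:nonzero}

The polynomial $F$ is non-zero, has integer coefficients, and satisfies $\log\|F\|\ll d_1$. We apply Theorem \ref{theoroth} with $D_i=2kd_i$. By \eqref{eq:sep} we have $D_i/D_{i+1}=n_{i+1}/n_i\geq2m^3$.

If $m_0$ is large enough, then \eqref{eq:sizex} gives $\log|x_i|\geq n_i$, so that $D_i\log|x_i|\geq L$. On the other hand,
$$
(3m^3)^m\big(D_1+\cdots+D_m+\log\|F\|\big)\ll(3m^3)^m\frac L{n_1}\leq\Big(\frac3m\Big)^mL,
$$
and the left-hand side is less than $L$ if $m_0$ is large enough. Hence there exists ${\bf j}$ such that
\begin{equation}\label{eq:z}
z:=\partial_{\bf j}F(x_1,\ldots,x_m)\in\Z\setminus\{0\}\qquad\mbox{and}\qquad\sum_{i=1}^m\frac{j_i}{d_i}\leq2k.
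\end{equation}

\subsection{An upper bound for $|z|$}\label{ssec:upper}

On the circle $|X-x_i|=1$ we have $|P(X)|\ll n_i!$, and $|X|^r\ll n_i!$ for $0\leq r<k$, by \eqref{eq:sizex}. Since $n_i!\leq n_i^{n_i}$, Cauchy's inequality gives
$$
\big|\partial_{j_i}P^{[\nu_i]}(x_i)\big|\leq\exp\big((a_i+1)(n_i\log n_i+O(1))\big).
$$
Using \eqref{eq:di} and \eqref{eq:F} we deduce that
$$
\log|z|\leq L\max_{\nu\in\calA}\sum_{i=1}^m\frac{a_i}{d_i}\log n_i+O(L).
$$
Put $n_0=1$. For $\nu\in\calA$, partial summation and \eqref{eq:strip} yield
$$
\sum_{i=1}^m\Big(\frac{a_i}{d_i}-\frac12\Big)\log n_i=\sum_{s=1}^m\log\frac{n_s}{n_{s-1}}\sum_{i=s}^m\Big(\frac{a_i}{d_i}-\frac12\Big)\leq g\log n_m.
$$
Therefore
\begin{equation}\label{eq:upper}
\log|z|\leq\frac L2\sum_{i=1}^m\log n_i+O(L\log n_m).
\end{equation}

\subsection{Divisibility of $z$, and end of the proof}\label{ssec:lower}

For a prime $p\leq n_m$, let $I_p$ be the set of indices $i$ such that $n_i\geq p$, and let $m_p=\#I_p$. The set $I_p$ is of the form $\{s,\ldots,m\}$. We put $\varepsilon_p=1$ if $p\in\calP$, and $\varepsilon_p=0$ otherwise. We claim that
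\begin{equation}\label{eq:vp}
v_p(z)\geq\frac Lp\Big(\frac{m_p}2+\varepsilon_p\frac m{4k}-g-2k\Big)-2k\big(1+v_p(\Delta)\big)\sum_{i\in I_p}d_i.
\end{equation}

Assume first that $p\notin\calP$. We use the expansion \eqref{eq:F}, and the inequality $v_p(P(x_i))\geq n_i/p-1$. By Lemma \ref{lemQ}$(ii)$, the contribution to $z$ of any $\nu\in\calA$ has valuation at least
$$
\sum_{i\in I_p}\max(a_i-j_i,0)\Big(\frac{n_i}p-1\Big)\geq\frac Lp\sum_{i\in I_p}\frac{a_i-j_i}{d_i}-\sum_{i\in I_p}d_i.
$$
By \eqref{eq:strip} and \eqref{eq:z} we have $\sum_{i\in I_p}(a_i-j_i)/d_i\geq m_p/2-g-2k$. This proves \eqref{eq:vp} in this case.

Assume now that $p\in\calP$, so that $m_p=m$. Let $(\rho_1,\ldots,\rho_m)\in\calC$ be such that $\rho_i$ is remote from $x_i$ at $p$ for all $i$. Then
$$
v_p\big(Q_{\rho_i}(x_i)\big)=v_p(P(x_i))-v_p(x_i-\rho_i)\geq\frac{n_i}p-1-v_p(\Delta).
$$
This time we use the expansion \eqref{eq:FQ}. Let $\mu$ be such that $c_\mu\neq0$, and put $b_i=\lfloor\mu_i/(k-1)\rfloor$. We have $b_i\leq2kd_i$. By \eqref{eq:di} and \eqref{eq:mu},
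$$
\sum_{i=1}^m\frac{b_i}{d_i}\geq\frac m{k-1}\Big(\frac k2-\frac14\Big)-1\geq\frac m2+\frac m{4k}-1.
$$
By Lemma \ref{lemQ}$(ii)$, and since $c_\mu\in\OK$, the contribution of $\mu$ to $z$ has valuation at least
$$
\sum_{i=1}^m\max(b_i-j_i,0)\Big(\frac{n_i}p-1-v_p(\Delta)\Big)\geq\frac Lp\sum_{i=1}^m\frac{b_i-j_i}{d_i}-2k\big(1+v_p(\Delta)\big)\sum_{i=1}^md_i.
$$
With \eqref{eq:z}, this completes the proof of \eqref{eq:vp}.

\medskip

We multiply \eqref{eq:vp} by $\log p$ and sum over all $p\leq n_m$. By \eqref{eq:mertens} we have
$$
\sum_{p\leq n_m}m_p\frac{\log p}p=\sum_{i=1}^m\sum_{p\leq n_i}\frac{\log p}p=\sum_{i=1}^m\log n_i+O(m)
$$
and
$$
\sum_{p\leq n_m}\big(1+v_p(\Delta)\big)\log p\sum_{i\in I_p}d_i\leq\sum_{i=1}^md_i\Big(\log\Delta+\sum_{p\leq n_i}\log p\Big)\ll mL.
$$
Moreover $m\leq\log n_m$ by \eqref{eq:sep}. Since $z$ is a non-zero integer, we obtain
\begin{equation}\label{eq:lower}
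\log|z|\geq\frac L2\sum_{i=1}^m\log n_i+\frac{Lm}{4k}\sum_{p\in\calP}\frac{\log p}p-O(L\log n_m).
\end{equation}
The first terms of \eqref{eq:upper} and \eqref{eq:lower} are equal. Comparing the remaining ones proves Proposition~\ref{prop1}.

\begin{Remark}
The error term $O(L\log n_m)$ is the reason why we do not obtain finiteness. It comes in part from the primes between $n_1$ and $n_m$, which divide only some of the $n_i!$. If $\log n_{i+1}$ is much larger than $\log n_i$ for each $i$, this term exceeds the gain in \eqref{eq:lower} for every choice of $\calP$. So the argument is compatible with an infinite sequence of solutions that grows fast enough.
\end{Remark}

\section{Proof of Proposition \ref{prop2}: neighbouring solutions}\label{sec5}

We compare the size and the divisibility of the integer
$$
V=\prod_{i\neq j}(x_i-x_j).
$$
It is non-zero because the numbers $P(x_i)=A\,n_i!$ are pairwise distinct. This type of argument is classical in the study of divisors in residue classes \cite{lenstra} and of small roots of polynomial congruences \cite{KS}. From \eqref{eq:sizex} and $(T+h)!\leq T!\,(2T)^h$ we get
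\begin{equation}\label{eq:Vupper}
\log|V|\leq\frac{M^2}k\big(\log T!+h\log(2T)+O(1)\big).
\end{equation}

For a prime $p$, put $w_p=v_p(T!)-kv_p(\Delta)$. Let $k_p=k-1$ if $p\in\calP$, and $k_p=k$ otherwise. We claim that
\begin{equation}\label{eq:Vp}
v_p(V)\geq\frac{M^2}{k_p}\,w_p-Mv_p(T!).
\end{equation}
This is clear if $w_p\leq0$, so assume that $w_p>0$. Denote by $e_\rho$ the multiplicity of $\rho$ as a root of $P$. Assign to each $x_i$ a root $\rho$ for which $v_p(x_i-\rho)$ is maximal, and let $M_\rho$ be the number of indices $i$ to which $\rho$ is assigned.

Let $\rho$ be the root assigned to $x_i$. Since $v_p(P(x_i))\geq v_p(T!)$, Lemma \ref{lemremote}$(i)$ gives $e_\rho v_p(x_i-\rho)\geq w_p$. Moreover $\rho$ is not remote from $x_i$ at $p$. Otherwise all roots would be remote from $x_i$, and we would have $v_p(P(x_i))\leq kv_p(\Delta)$, contrary to $w_p>0$. So if $p\in\calP$, at least one root is never assigned. In all cases, the sum of the $e_\rho$ over the roots with $M_\rho\neq0$ is at most $k_p$.

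If the same root $\rho$ is assigned to $x_i$ and $x_j$, then $v_p(x_i-x_j)\geq w_p/e_\rho$. By the Cauchy--Schwarz inequality,
$$
v_p(V)\geq w_p\sum_{\rho\in\calR}\frac{M_\rho(M_\rho-1)}{e_\rho}\geq w_p\Big(\frac{M^2}{k_p}-M\Big).
$$
This proves \eqref{eq:Vp}, because $w_p\leq v_p(T!)$.

Finally we multiply \eqref{eq:Vp} by $\log p$ and sum over all primes. Since $\frac1{k-1}-\frac1k\geq\frac1{k^2}$, we obtain
$$
\log|V|\geq M^2\Big(\frac{\log T!}k+\frac1{k^2}\sum_{p\in\calP}v_p(T!)\log p-k\log\Delta\Big)-M\log T!.
$$
Together with \eqref{eq:Vupper}, this proves Proposition \ref{prop2}.

\bigskip

\noindent Keywords: Brocard--Ramanujan equation, polynomial-factorial equations, Roth's lemma, auxiliary polynomials.

\medskip

\noindent MSC 2020: 11D45 (Primary), 11D85, 11J68 (Secondary)

\end{document}
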